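\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsthm,amssymb,amsmath,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fd}{\mathfrak d}
\newcommand{\sU}{\mathsf U}
\newcommand{\sN}{\mathsf N}
\newcommand{\sD}{\mathsf D}
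\newcommand{\bH}{\mathbf H}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Harm}{Harm}
\newcommand{\smallmat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

\begin{document}

\title[A Gross--Kohnen--Zagier theorem for Darmon points]
{A Gross--Kohnen--Zagier theorem for Darmon points over fields with one complex place}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a number field with exactly one complex place, and let $E/F$ be a modular
elliptic curve with root number $-1$ and split multiplicative reduction at a prime $\fp$.
Trifkovi\'c and Guitart--Masdeu--\c{S}eng\"un attach to suitable quadratic extensions $K/F$
certain $\fp$-adic points, which are conjectured to be global and to behave like Heegner
points. We prove that, as $K$ runs over the totally complex extensions satisfying a Heegner
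hypothesis, the traces of these points lie on a single $\Q$-line, and that their positions
on the line are square roots of the central $L$-values of the quadratic twists of $E$.
The curve need not be a base change, and no $p$-adic family of classical forms is required.
The proof compares linking numbers of closed geodesics in a tower of hyperbolic $3$-manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Dar}, Darmon attached to an elliptic curve over $\Q$ and a real quadratic field a
supply of $p$-adic points which should share the main properties of Heegner points.
The construction was carried over to imaginary quadratic base fields by Trifkovi\'c
\cite{Tri}, to totally real ones by Greenberg \cite{Gre}, and to fields of any signature by
Guitart, Masdeu and \c{S}eng\"un \cite{GMS}; an adelic treatment is given in \cite{GMM}.
Base fields with a complex place are of special interest, because no Shimura curve is
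available there to produce rational points.

One of the expected properties is the analogue of the theorem of Gross, Kohnen and Zagier
\cite{GKZ}: the traces of the points attached to different quadratic extensions should be
rational multiples of one point, with multipliers governed by central values of twisted
$L$-functions. Over $\Q$ a result of this kind is due to Darmon and Tornar\'ia \cite{DT},
building on Bertolini--Darmon \cite{BD}; see also \cite{DV}, and \cite{Gar} for a
conjecture in the archimedean setting. The method of \cite{BD} and \cite{DT} is to write the
logarithm of a Darmon point as the derivative of a toric period along a Hida family, and to
factor this period at the classical members of the family. Over a field with a complex
place, a Hida family may have only finitely many classical members (\cite{CM}, \cite{Ser}),
and the method breaks down. To our knowledge, the only rationality results over such fields
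concern forms which are base changes from $\Q$ \cite{Ven}. For other curves the evidence
has been numerical (\cite{Tri}, \cite{GMS}).

We prove a theorem of Gross--Kohnen--Zagier type with no base change hypothesis.
Let $F\subset\C$ be a non-real number field with exactly one complex place, for example an
imaginary quadratic or a complex cubic field. Let $E/F$ be a \emph{modular} elliptic curve:
there is a cuspidal representation $\pi$ of $\PGL_2(\A_F)$, of parallel weight $2$, which
matches $E$ at every place. Suppose that the conductor of $E$ is a product
$\fn=\fp\fn^+\fn^-$ of pairwise coprime ideals, and that:
\begin{itemize}
\item $E$ has split multiplicative reduction at the prime $\fp$;
\item $\fn^-$ is squarefree, and the number of its prime factors has the same parity as the
number of real places of $F$;
\item the root number of $E/F$ is $-1$.
\end{itemize}
Let $\cK$ be the set of totally complex quadratic extensions $K/F$ in which the primes
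dividing $\fn^+$ split and the primes dividing $\fp\fn^-$ are inert. For $K\in\cK$, write
$\fd_K$ for the relative discriminant and $E^K$ for the quadratic twist. The root number of
$E/K$ is $-1$, so that of $E^K/F$ is $+1$.

Darmon points lie on the Tate curve whose parameter is the automorphic period
$q\in F_\fp^\times$ of $\pi$. This curve is conjectured to be isogenous to $E/F_\fp$, but
we do not need this. Adding up the points attached to the maximal order of $K$, and taking
the trace from $K_\fp$ to $F_\fp$, gives an element
\[P_K\in\mathcal A:=(F_\fp^\times/q^\Z)\otimes_\Z\Q\]
(see Definition \ref{def:P}). We write $\mathcal A$ additively. As a $\Q$-vector space it
has uncountable dimension.

\begin{theorem}\label{thm:main}
There are a point $P\in\mathcal A$, a constant $c\neq0$ and rational numbers $b_K$ such
that, for every $K\in\cK$,
\[P_K=b_K\cdot P\qquad\text{and}\qquad b_K^2=c\cdot\sqrt{N\fd_K}\cdot L(E^K,1).\]
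\end{theorem}

There are infinitely many $K\in\cK$ with $L(E^K,1)\neq0$ by \cite{FH}, so we obtain at once
the following.

\begin{corollary}
\begin{enumerate}
\item If $L(E^K,1)=0$, then $P_K=0$.
\item If $P_K\neq0$ for one $K\in\cK$, then $P_K\neq0$ for exactly those $K\in\cK$ with
$L(E^K,1)\neq0$, and in particular for infinitely many $K$.
\item Suppose that the Tate curve of parameter $q$ is isogenous to $E/F_\fp$, so that
$\mathcal A\simeq E(F_\fp)\otimes\Q$. If one non-zero $P_K$ lies in $E(F)\otimes\Q$, then all
the $P_K$ do, and their N\'eron--Tate heights are proportional to $\sqrt{N\fd_K}\,L(E^K,1)$.
\end{enumerate}
\end{corollary}

Here is the plan of the proof. The point $P_K$ comes from a sum $Z_K$ of closed geodesics
in a hyperbolic $3$-manifold. Given $K,K'\in\cK$, we choose an auxiliary quadratic character
$\chi$ and form cycles $W_K$ and $W_{K'}$ weighted by genus characters. The period of $\pi$
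along $W_K$ is a square root of $L(E^\chi,1)L(E^K,1)$. For any automorphic form, the product
of its periods along $Z_K$ and $W_{K'}$ should then be a square root of a product of four
$L$-values which is symmetric in $K$ and $K'$. We prove this symmetry geometrically, signs
included, by counting pairs of geodesics. It gives
\[\lk(Z_K,W_{K'})=\lk(Z_{K'},W_K)\]
at every level $\fp^n$. Linking numbers involve the whole spectrum of the Laplacian, and
they also detect torsion in homology, so this identity survives the absence of classical
forms in the Hida family. Finally, we recover $P_K$ modulo high powers of $p$ from linking
numbers.

The count of pairs of geodesics is close in spirit to the count of pairs of quadratic forms
in \cite{GKZ} and to Jacquet's relative trace formula \cite{Jac}.
Proposition \ref{prop:derivative} is a finite level substitute for the derivative formula of
\cite{BD}. For linking numbers computed with the heat kernel see \cite{Bou}, and for other
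arithmetic properties of linking numbers of geodesics see \cite{Chr}.

\begin{remark}
We do not prove that $P$ is global, or that it is non-zero when $L'(E,1)\neq0$.
The hypothesis of split reduction plays the role of the sign condition in \cite{BD}.
For non-split reduction the interesting part of the Darmon point has trace zero to $F_\fp$,
and our argument does not apply to it.
\end{remark}

\begin{remark}
There is no condition on the class number of $F$, on the residue characteristic $p$ of
$\fp$, or on $E[p]$. Over imaginary quadratic fields, modularity is known in many cases
\cite{CN} and has been announced in general \cite{OAI}.
\end{remark}

\section{Darmon points}

This section fixes notation and recalls the construction of $P_K$ in the form we need.

\subsection{Hyperbolic manifolds and Hecke operators}\label{sec:Hecke}
Let $B/F$ be the quaternion algebra ramified at the real places and at the primes dividing
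$\fn^-$; the case $B=\M_2(F)$ is allowed. Let $G$ be the algebraic group
$B^\times/F^\times$, and view $\pi$ as a representation of $G(\A_F)$ by the
Jacquet--Langlands correspondence. Fix an Eichler order $R$ of level $\fn^+$, identify
$R_v=\M_2(\cO_v)$ for $v\nmid\fn^+\fn^-$, and let $U_v^0$ be the image of $R_v^\times$ in
$G(F_v)$. Put $\cO=\cO_\fp$, fix a uniformizer $\varpi$ of $\cO$, and let
$\xi=\smallmat100\varpi$.

The group $G(F)\subset\PGL_2(\C)$ acts on hyperbolic space $\HH^3$. Let $\A_f$ be the ring of
finite adeles of $F$. Fix an open normal subgroup $U^\fp=\prod_{v\ne\fp}U_v$ of
$\prod_{v\neq\fp}U_v^0$, so small that $G(F)$ acts freely on
$\HH^3\times G(\A_f)/U^\fp U^0_\fp$. For an open subgroup $U\subseteq U^0_\fp$ put
\[Y_U=G(F)\backslash\bigl(\HH^3\times G(\A_f)/U^\fp U\bigr).\]
This is an oriented hyperbolic $3$-manifold of finite volume. We write $Y$ for it when
$U=U^0_\fp$, and $Y_0(\fp^n)$ when $U$ is the group $U_0(\fp^n)$ of matrices which are upper
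triangular modulo $\fp^n$.

Chains on $Y_U$ are finite and piecewise smooth. We identify a chain with its full preimage,
which is a $G(F)$-equivariant function on $G(\A_f)/U^\fp U$ with values in locally finite
chains on $\HH^3$. Differential forms are treated in the same way. Hecke operators act on
both by right translation; pull-back is inclusion and push-forward is the trace. We use the
usual operators $T_v$, the sum $\varepsilon$ of the elements of the finite group
$\prod_{v\ne\fp}U^0_v/U_v$, and, at level $\fp^n$ with $n\geq1$, the operator
\begin{equation}\label{eq:U}
(\sU\Phi)(g)=\sum_{b\in\cO/\fp}\Phi\bigl(g\smallmat10{b\varpi^n}1\xi\bigr).
\end{equation}
The $T_v$ and $\varepsilon$ are self-adjoint. As $\pi_\fp$ is the Steinberg representation,
$\sU$ and its adjoint act as the identity on its $U_0(\fp)$-fixed line. For a polynomial $r$
in the $T_v$ and $\varepsilon$, let $r(\pi)$ be its eigenvalue on the new vector of $\pi$.

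By strong multiplicity one and the description of the cohomology in \cite{Har}, we may fix
a finite set $\Sigma$ of primes $v\nmid\fn$ with $U_v=U^0_v$ such that:
\begin{itemize}
\item the quotient of $H_1(Y_0(\fp),\Q)$ by the operators $T_v-T_v(\pi)$, for $v\in\Sigma$,
and $\varepsilon-\varepsilon(\pi)$ has dimension one;
\item there is $t\in\Z[T_v:v\in\Sigma]$ which kills $H_1(Y,\Z)$ and $H_2(Y,\Z)$ and has
$t(\pi)\neq0$.
\end{itemize}
The second property holds because $\pi$ is ramified at $\fp$. We fix such a $t$.

\subsection{Geodesic cycles}
Let $V\subset B$ be the space of elements of trace zero, with the bilinear form
$(x,y)=\frac12(xy+yx)$ and the action $g\cdot x=gxg^{-1}$. Let $d\in F^\times$ be a
non-square such that $F(\sqrt d)$ embeds in $B$, fix $\sqrt d\in\C$, and let $\Omega_d$ be the
quadric $x^2=d$ in $V$. For $x\in\Omega_d(F)$, let $\ell_x\subset\HH^3$ be the oriented
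geodesic from the eigenline of $x$ for $-\sqrt d$ to the eigenline for $\sqrt d$.

Let $\eta$ be a Hecke character with $\eta^2=1$ which is trivial at infinity, and write
$\eta(g)=\eta(\Nrd g)$. Let $\varphi$ be a locally constant, compactly supported function on
$\Omega_d(\A_f)$ with $\varphi(u^{-1}\cdot x)=\eta(u)\varphi(x)$ for $u\in U^\fp U$. Then
\[Z(d,\eta,\varphi)\colon\ g\longmapsto\eta(g)\sum_{x\in\Omega_d(F)}\varphi(g^{-1}\cdot x)\,\ell_x\]
is a $1$-cycle on $Y_U$. It is a finite combination of closed geodesics, since the relative
unit group of $F(\sqrt d)/F$ has rank one. A Hecke operator at $v$ takes it to a cycle of the
same shape, changing $\varphi$ only at $v$.

For $x\in\M_2(F_v)$ of trace zero, define a binary quadratic form by $q_x(u)=\det(u,xu)$,
for $u\in F_v^2$. Its discriminant is $4x^2$, and
\begin{equation}\label{eq:q}
q_{g^{-1}\cdot x}(u)=\det(g)^{-1}q_x(gu).
\end{equation}

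Now let $K=F(\sqrt d)\in\cK$, with $d$ a unit at $\fp$. For finite $v\neq\fp$, consider the
$x\in\Omega_d(F_v)$ such that $F_v[x]\cap R_v$ is the maximal order of $F_v[x]$. They form one
$U_v^0$-orbit if $v\nmid\fn$, and two orbits if $v\mid\fn$. Choose one orbit (an orientation)
and let $\varphi_{K,v}$ be its characteristic function. For $v\nmid2d\fn$ this is the
characteristic function of $R_v\cap\Omega_d(F_v)$. Put
$\varphi_K^\fp=\bigotimes_{v\neq\fp}\varphi_{K,v}$.

At $\fp$, fix $x_0\in V(F_\fp)$ such that $q_{x_0}$ is the norm form of the unramified
quadratic extension of $\cO$. Put $d_0=x_0^2$ and $\cH=U_\fp^0\cdot x_0$. For $x\in\cH$, the
form $q_x$ is integral and takes unit values on primitive vectors. Write $d=c_K^2d_0$ with
$c_K\in F_\fp^\times$, and identify $\Omega_d(F_\fp)$ with $\Omega_{d_0}(F_\fp)$ by
$x\mapsto x/c_K$. Sending $x$ to its fixed point $\tau_x$ with eigenvalue $\sqrt{d_0}$
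identifies this set with the upper half plane $K_\fp\smallsetminus F_\fp$. Then $\cH$
corresponds to the points which reduce to the standard vertex of the Bruhat--Tits tree, and
$q_x(u_1,u_2)$ is a constant multiple of the norm of $u_1-\tau_xu_2$.

\subsection{Measure-valued classes and Darmon points}\label{sec:Darmon}
Every $U^0_\fp$-module defines a local system on $Y$. The construction of \cite{GMS} and
\cite[\S\S3--4]{GMM} attaches to $\pi$ a Hecke eigenclass in the first cohomology of a
$\fp$-arithmetic group, with values in the $\Z$-valued measures of total mass zero on
$\PP^1(F_\fp)$. Let
\[\boldsymbol\mu\in H^1\bigl(Y,\mathrm{Meas}^0(\PP^1(F_\fp),\Z)\bigr)\]
be its restriction. Evaluation on the ball $\{(1:z):z\in\fp^n\}$ gives a class
$\omega_n\in H^1(Y_0(\fp^n),\Z)$. The class $\omega_1$ spans the new line of $\pi$, and
$\omega_n$ is its translate by $\xi^{n-1}$. Hence $\sU\omega_n=\omega_n$. Since $\pi$ is
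cuspidal, after multiplying $\boldsymbol\mu$ by a positive integer we may assume that
$\omega_1$, and with it every $\omega_n$, is Poincar\'e dual to a compact $2$-cycle.

Put $Z_K=Z(d,1,\varphi_K^\fp\otimes1_\cH)$, a cycle on $Y$. Giving the term $\ell_x$ the
coefficient $[g_\fp^{-1}\cdot x]$, we get a cycle $\mathbf Z_K$ with coefficients in the
divisor group $\Z[\cH]$, of degree $Z_K$. As $tZ_K$ is a boundary, there is a $2$-chain
$\mathbf A$ with coefficients in $\Z[\cH]$ such that $t\mathbf Z_K-\partial\mathbf A$ has
coefficients of degree zero. These pair with measures by the multiplicative integral
\[\Bigl\langle\mu,\sum_in_i[x_i]\Bigr\rangle=\lim_{n\to\infty}\prod_{u\in\PP^1(\cO/\fp^n)}
\Bigl(\prod_iq_{x_i}(u)^{n_i}\Bigr)^{\mu(u)}\in\cO^\times,\]
where $u$ denotes both a ball and a primitive vector representing a point in it.

\begin{definition}\label{def:P}
Put $J_K=\langle\boldsymbol\mu,t\mathbf Z_K-\partial\mathbf A\rangle\otimes t(\pi)^{-1}
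\in\cO^\times\otimes\Q$, and let $P_K$ be the image of $J_K$ in $\mathcal A$.
\end{definition}

The choice of $\mathbf A$ matters only through a class in $H_2(Y,\Z)$. This group is killed by
$t$, so $J_K$ is well defined. The points of \cite{Tri}, \cite{GMS} and \cite{GMM} are given
by the same recipe, with the $\fp$-arithmetic group in place of $Y$ and $u_1-\tau_xu_2$ in
place of its norm. By corestriction, $P_K$ is thus the trace to $F_\fp$ of the sum of the
Darmon points of conductor one, up to a non-zero rational factor. Definition \ref{def:P}
fixes this factor; as in \cite{GKZ}, embeddings are weighted by the inverse of the number of
their automorphisms of finite order.

\section{Genus cycles and complex $L$-functions}

From now on we fix $K=F(\sqrt d)$ and $K'=F(\sqrt{d'})$ in $\cK$, with $d$ and $d'$ units at
$\fp$. Every definition and statement has a counterpart with $K$ and $K'$ exchanged.

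\subsection{An auxiliary character}
We use the following result of Friedberg and Hoffstein \cite[Theorem B]{FH}. Prescribe the
components of a quadratic Hecke character $\chi$ at finitely many places. If one such $\chi$
has $\epsilon(\frac12,\pi\otimes\chi)=+1$, then infinitely many have
$L(\frac12,\pi\otimes\chi)\neq0$.

Let $S$ be a finite set of places containing $\Sigma$, the archimedean places, the places
with $U_v\neq U_v^0$, the divisors of $2\fn$, and the places where $d$ or $d'$ is not a unit.
Since $K$ and $K'$ are both inert at $\fp$, Chebotarev's theorem gives a prime $v_0\notin S$
inert in both. Choose also a rational prime $l$ which splits completely in $F$ and lies below
no place of $S\cup\{v_0\}$, and a prime $v_1\mid l$.

\begin{lemma}
There is a quadratic character $\chi$ with $L(E^\chi,1)\neq0$ such that:
\begin{enumerate}
\item $\chi_v=1$ for $v\in S\smallsetminus\{\fp\}$, and $\chi_\fp$ is unramified and non-trivial;
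\item $\chi$ is ramified at $v_0$ and $v_1$, and unramified at the other primes above $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Twisting by a character satisfying (1) changes the sign of the local root number at $\fp$,
and changes nothing at the other places of $S$. At $v\notin S$ it multiplies the local root
number by $\chi_v(-1)$, and $\prod_{v\notin S}\chi_v(-1)=1$. So the twist has root number
$+1$, and \cite{FH} applies.
\end{proof}

Fix such a $\chi$, corresponding to $F(\sqrt\delta)$ with $\delta$ a unit at $\fp$. Put
$D=\delta dd'$. We take $\sqrt{\delta d}$, $\sqrt{\delta d'}$ and $\sqrt D$ to be the products
of the chosen complex square roots of $\delta$, $d$ and $d'$.

\subsection{Genus cycles in a tower}\label{sec:tower}
For finite $v\neq\fp$, define a function $\psi_{K,v}$ on $\Omega_{\delta d}(F_v)$ as follows.
If $\delta$ is a square in $F_v$, fix a square root and put
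$\psi_{K,v}(y)=\varphi_{K,v}(y/\sqrt\delta)$. Otherwise $v\notin S$, and after rescaling $y$
by an element of $F_v^\times$ we may assume that $\delta$ is a unit or a uniformizer at $v$.
The square root and the scaling factor are chosen to be the same for $K$ and $K'$. We let
$\psi_{K,v}$ vanish outside $R_v$, and for $y\in R_v$ we put
\[\psi_{K,v}(y)=\begin{cases}1&\text{if $\delta$ is a unit,}\\
\chi_v(q_y(u))\ \text{ for any $u$ with $q_y(u)\in\cO_v^\times$}&\text{if $\delta$ is a uniformizer.}\end{cases}\]
The second case is the classical genus character. There, the non-zero values of $q_y$ form a
coset of the norm group $F_v^{\times2}\cup-\delta dF_v^{\times2}$. As $\chi_v(-\delta)=1$, the
definition is unambiguous, and
\begin{equation}\label{eq:genus}
\chi_v(q_y(u))=\psi_{K,v}(y)\,\chi_v(d)^{\ord_vq_y(u)}\qquad\text{for all }u\neq0.
\end{equation}
By \eqref{eq:q}, the function $\psi_K^\fp=\bigotimes_{v\neq\fp}\psi_{K,v}$ transforms by $\chi$
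under each $U_v^0$.

Fix a continuous surjective homomorphism $\lambda\colon\cO^\times\to\Z_p$. For $n\geq1$ define
$m=m(n)$ by $\lambda(1+\fp^n)=p^m\Z_p$. Then $m(1)=0$ and $m(n)\to\infty$. Let
\[U_n=\left\{\smallmat{a_1}{*}{*}{a_2}\in U_0(\fp^n):\lambda(a_1/a_2)\equiv0\bmod p^m\right\},
\qquad Y_n=Y_{U_n}.\]
The covering $Y_n\to Y_0(\fp^n)$ is cyclic of degree $p^m$, and $Y_1=Y_0(\fp)$. The covering
group is generated by the right translation $\sigma$ by $\smallmat a001$, where
$\lambda(a)=1$. Put $X=\sigma-1$. Formula \eqref{eq:U} defines $\sU$ on $Y_n$ too. Let $\T$ be
the commutative $\Z_p$-algebra of operators on the chains of $Y_n$ generated by $\sigma$,
$\sU$, $\varepsilon$ and the $T_v$ with $v\in\Sigma$.

Let $e_1=(1,0)$, and let $\varphi_n$ be the characteristic function of
\[\{x\in\cH:\lambda(q_x(e_1))\equiv0\bmod p^m\}.\]
Fix a square root of $\delta d_0$ in $F_\fp$. The map
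$y\mapsto\frac12\bigl(1+y/(c_K\sqrt{\delta d_0})\bigr)$ identifies $\Omega_{\delta d}(F_\fp)$
with the set of idempotents $\smallmat\alpha\beta\gamma{1-\alpha}$ of rank one. Let $\psi_n$
be the characteristic function of the subset where
\[\alpha\in\cO,\qquad\varpi^n\beta\in\cO^\times,\qquad\lambda(\varpi^n\beta)\equiv0\bmod p^m.\]
On these sets, acting by the inverse of an element of $U_0(\fp^n)$ multiplies $q_x(e_1)$ by
$a_1/a_2$ and $\beta$ by $a_2/a_1$, modulo $1+\fp^n$. Hence $\varphi_n$ and $\psi_n$ are
$U_n$-invariant, and we have cycles on $Y_n$
\[Z_{K,n}=Z(d,1,\varphi_K^\fp\otimes\varphi_n),\qquad
W_{K,n}=(-1)^nZ(\delta d,\chi,\psi_K^\fp\otimes\psi_n).\]

\begin{lemma}\label{lem:trace}
The push-forward of $W_{K,n+1}$ to $Y_n$ is $\sU W_{K,n}$.
\end{lemma}

\begin{proof}
Representatives of $U_n/U_{n+1}$ are the products $\smallmat10{b\varpi^n}1\smallmat a001$,
where $b\in\cO/\fp$ and $\lambda(a)$ runs over $p^{m(n)}\Z_p/p^{m(n+1)}\Z_p$. The sum over $a$
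turns $\psi_{n+1}(y)$ into $\psi_n(\xi^{-1}\cdot y)$. Now compare with \eqref{eq:U}, using
$\chi_\fp(\xi)=-1$.
\end{proof}

\subsection{A special value formula}
Put $\LL_K=\omega_1(W_{K,1})\in\Z$. This does not depend on $\lambda$.

\begin{proposition}\label{prop:Wald}
There is a constant $c_0\neq0$ such that
\[\LL_K^2=c_0\sqrt{N\fd_K}\,L(E^K,1)\qquad\text{and}\qquad
\LL_{K'}^2=c_0\sqrt{N\fd_{K'}}\,L(E^{K'},1).\]
\end{proposition}

\begin{proof}
In this proof, \emph{constant} means non-zero and the same for $K$ and $K'$. Let
$K_\chi=F(\sqrt{\delta d})$. No prime ramifies in both $K$ and $F(\sqrt\delta)$. Hence
$N\fd_{K_\chi}/N\fd_K$ is a constant, and the composite of $\chi$ with the norm is an
unramified character of $K_\chi$. The $L$-function of $E/K_\chi$ twisted by it is
$L(E^\chi,s)L(E^K,s)$.

The group $G(F)$ acts transitively on $\Omega_{\delta d}(F)$, with stabilizer
$T=K_\chi^\times/F^\times$. Represent $\omega_1$ by a cuspidal harmonic form and unfold. Up to
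sign, $\LL_K$ becomes a constant multiple of
\[\int_{T(F)\backslash T(\A_F)}f(z)\chi(z)\,dz.\]
Here $dz$ is a fixed measure at infinity and gives volume one to the image of the local units
at each finite place. The vector $f\in\pi$ is a pure tensor of constant norm, with the
following components.
\begin{itemize}
\item For finite $v\neq\fp$, the vector $f_v$ is fixed by the units of a conjugate of $R_v$
which contains the maximal order of $K_{\chi,v}$.
\item At the complex place, $f_v$ lies in the minimal type and is fixed by the maximal compact
subgroup of $T(\C)$.
\item Realize $\pi_\fp$ on the locally constant functions on $\PP^1(F_\fp)$ modulo constants,
with $T(F_\fp)$ diagonal. Then $f_\fp=-1_{\cO^\times}$, because $\psi_1$ selects the oriented
edges of the tree which enter the apartment of $T$ from outside.
\end{itemize}
Apply Waldspurger's formula \cite{Wal}, with the local factors at $v\nmid\fn\infty$ evaluated
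as in \cite[Theorems 1.8 and 1.9]{CST}. It says that the squared absolute value of the integral
is a constant multiple of
\[\sqrt{N\fd_{K_\chi}}\;L(E^\chi,1)\,L(E^K,1)\prod_{v\mid\fn\infty}\alpha_v,\]
where $\alpha_v$ is the normalized integral over $T(F_v)$ of the matrix coefficient of $f_v$
against $\chi_v$. For $v\mid\fn\infty$ the local data for $K$ and $K'$ are isomorphic. It
remains to see that $\alpha_v\neq0$, that is, that the $(T(F_v),\chi_v)$-equivariant functional
on $\pi_v$ does not kill $f_v$.

For $v\mid\fn^+\fn^-$ this is \cite{GP}, and for real $v$ it is clear. At the complex place the
functional is a Mellin transform of the positive Bessel function $K_0$. At $\fp$, the torus
acts trivially on $\pi_\fp/C_c^\infty(F_\fp^\times)$ while $\chi_\fp\neq1$. So the functional is
non-zero on $C_c^\infty(F_\fp^\times)$. There it is integration against the unramified character
$\chi_\fp$, which does not kill $1_{\cO^\times}$.
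\end{proof}

\section{Linking numbers}

In this section we compare the relative position of $Z_{K,n}$ and $W_{K',n}$ with that of
$Z_{K',n}$ and $W_{K,n}$. We fix a ring embedding $\Z_p\hookrightarrow\C$, use it to view chains
over $\Z_p$ as complex chains, and put $\T_\C=\T\otimes_{\Z_p}\C$.

\subsection{Pairs of geodesics}
Let $b\in F$. Since $D$ is not a square, $b^2\neq D$. Over $F$ or a completion of $F$, a
\emph{pair} consists of $x,y\in V$, and a \emph{dual pair} of $x',y'\in V$, such that
\[x^2=d,\quad y^2=\delta d',\quad(x,y)=b;\qquad x'^2=d',\quad y'^2=\delta d,\quad(x',y')=b.\]
The element $w=xy-b$ anticommutes with $x$ and $y$, and $w^2=b^2-D$. So a pair exists if and
only if $B$ is isomorphic to the quaternion algebra $(d,b^2-D)$. In particular, a pair exists
over $F$ if one exists over every $F_v$. As $x$ and $y$ generate $B$, the group $G$ acts simply
transitively on pairs. The same holds for dual pairs.

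\begin{lemma}\label{lem:disjoint}
For any $x\in\Omega_d(F)$ and $y\in\Omega_{\delta d'}(F)$, the geodesics $\ell_x$ and $\ell_y$ are
disjoint. Hence no Hecke translate of $Z_{K,n}$ meets a Hecke translate of $W_{K',n}$.
\end{lemma}

\begin{proof}
Let $b=(x,y)$. We have $b\neq0$, since $(d,-D)$ is ramified at $v_0$ and $B$ is not. Among the
primes above $l$, the element $b^2/D$ has odd valuation only at $v_1$. As $l$ splits completely,
$b^2/D$ lies in no proper subfield of $F$, and so it is not real. But if the geodesics met,
$b/\sqrt D$ would be the cosine of their angle.
\end{proof}

Suppose that a pair and a dual pair are given over a field $F'\in\{F,F_v\}$ in which $\delta$ is
not a square. Let a bar denote the conjugation of $F'(\sqrt\delta)/F'$. By Skolem--Noether there
is $k\in(B\otimes F'(\sqrt\delta))^\times$, unique up to scalars, with
\[kx'k^{-1}=y/\sqrt\delta,\qquad ky'k^{-1}=\sqrt\delta\,x.\]
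Both $\bar k$ and $wk$ satisfy these equations with the signs on the right reversed. Thus
$wk=\rho\bar k$ for a scalar $\rho$, and $\rho\bar\rho=b^2-D$. Taking reduced norms shows that
\[\theta=\frac{\Nrd k}{\rho\sqrt\delta}\]
lies in $F'^\times$. Multiplying $k$ by a scalar $a$ multiplies $\rho$ by $a/\bar a$ and $\theta$
by $a\bar a$. So $\theta$ is well defined modulo norms, and by Hilbert's Theorem 90 we may take
$\rho$ to be any element of norm $b^2-D$. Conjugating the pair, or the dual pair, by $g$
multiplies $\theta$ by $\Nrd g$ modulo squares.

\subsection{Local integrals}
Let $h$ be a monomial in $\sigma$, $\sU$ and the $T_v$ with $v\in\Sigma$. Write $\varphi_v$,
$\psi_v$, $\varphi'_v$, $\psi'_v$ for the local weight functions of $Z_{K,n}$, $hW_{K',n}$,
$Z_{K',n}$, $hW_{K,n}$, respectively. For finite $v$, a pair and a dual pair over $F_v$, put
\[I_v=\int_{G(F_v)}\chi_v(g)\varphi_v(g^{-1}\cdot x)\psi_v(g^{-1}\cdot y)\,dg,\qquad
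I'_v=\int_{G(F_v)}\chi_v(g)\varphi'_v(g^{-1}\cdot x')\psi'_v(g^{-1}\cdot y')\,dg,\]
where the level subgroup at $v$ has volume one. Put $I_v=0$ if there is no pair over $F_v$, and
$I'_v=0$ if there is no dual pair.

\begin{lemma}\label{lem:local}
Either $I_v=I'_v=0$, or both are non-zero and $I_v=\chi_v(2\theta)I'_v$. The factor
$\chi_v(2\theta)$ is understood to be $1$ if $\delta$ is a square in $F_v$.
\end{lemma}

\begin{proof}
Conjugating the pair by $g$ multiplies both $I_v$ and $\chi_v(\theta)$ by $\chi_v(g)$, and
likewise for the dual pair. So we may choose convenient representatives.

\emph{Case 1: $\delta$ is a square in $F_v$.} The formulas $x'=y/\sqrt\delta$ and
$y'=\sqrt\delta\,x$ give a bijection from pairs to dual pairs. Then $I_v=I'_v$, by the definition
of the weights and the self-adjointness of $T_v$.

\emph{Case 2: $v=\fp$.} Let $a=c_{K'}/c_K$, a unit with $d'=a^2d$. The formulas $x'=ax$ and
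$y'=y/a$ give a bijection under which the two integrands coincide. We may take
$k=a\sqrt\delta\,x+y$. One computes
\[wk=-(b+ad\sqrt\delta)\,\bar k,\qquad\Nrd k=-2a\sqrt\delta\,(b+ad\sqrt\delta).\]
Hence $\theta=2a$ and $\chi_\fp(2\theta)=1$.

In the remaining cases $v\notin S$. Rescaling $y$ and $y'$ changes $\theta$ by a square, so we
may assume that $\delta$ is a unit or a uniformizer. The integral $I_v$ is a signed count of the
maximal orders containing $x$ and $y$. If $b\notin\cO_v$, both integrals vanish. If $b\in\cO_v$,
a pair or a dual pair generates an order of reduced discriminant $(b^2-D)$. We choose
representatives in $\M_2(\cO_v)$, and put $\nu=\ord_v(b^2-D)$.

\emph{Case 3: $\delta$ is a non-square unit.} If $\nu=0$, a pair and a dual pair exist and both
generate $\M_2(\cO_v)$. Thus $I_v=I'_v=1$. Moreover $k$ normalizes the standard maximal order
over $F_v(\sqrt\delta)$, so $\ord_v\theta$ is even.

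Let $\nu>0$. Then $D$ is a square, so exactly one of $d$ and $d'$ is a square. Say it is $d$; the
other case is the same, with the roles exchanged and $k^{-1}$ in place of $k$. A pair exists, and
it generates an Eichler order, because $\cO_v[x]\simeq\cO_v\times\cO_v$. The maximal orders
containing it form a segment of length $\nu$ in the tree, along which the signs alternate. A dual
pair exists if and only if $\nu$ is even. So $I_v=I'_v=0$ for odd $\nu$.

For even $\nu$, take the standard vertex to be an endpoint of the segment. Then $I_v=1$. Also
$I'_v=1$, since $x'$ lies in only one maximal order. Over the unramified extension
$F_v(\sqrt\delta)$, the dual pair also determines a segment of length $\nu$. The standard vertex
is its only Galois-fixed vertex, hence its midpoint. Now $k$ carries this segment to the first
one, so it moves the standard vertex a distance $\nu/2$. Therefore
$\ord_v\Nrd k\equiv\nu/2=\ord_v\rho\pmod2$, and $\chi_v(2\theta)=1$.

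\emph{Case 4: $\delta$ is a uniformizer.} If $b$ is a unit, then $\nu=0$, a pair and a dual pair
exist, and $I_v=\psi_v(y)$, $I'_v=\psi'_v(y')$. If $b$ is not a unit, then $\nu=1$, and a pair
exists if and only if $d$ is a square. It lies in exactly two maximal orders, which are exchanged
by $y$, so $I_v=\psi_v(y)(1+\chi_v(d'))$. Thus both integrals vanish unless $d$ and $d'$ are both
squares, and then $I_v=2\psi_v(y)$, $I'_v=2\psi'_v(y')$. In the non-vanishing cases we must
therefore show that
\begin{equation}\label{eq:sign}
\psi_v(y)=\chi_v(2\theta)\psi'_v(y').
\end{equation}

Choose $u\in\cO_v^2$ with $q_{y'}(u)$ a unit, and put
$u_1=(k+\bar k)u=(1+w/\rho)ku\in F_v^2$. The adjugate of $1+w/\rho$ is $1-w/\rho$, and
$(1+w/\rho)^2=(\rho+\bar\rho+2w)/\rho$. Hence, for $z\in\{x,y\}$,
\[q_z(u_1)=\rho^{-1}\det\bigl(ku,\,z(\rho+\bar\rho+2w)ku\bigr).\]
Using $xw=dy-bx$, $yw=by-\delta d'x$ and the definition of $k$, we obtain
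\begin{align*}
q_x(u_1)&=\theta\,\bigl((\rho+\bar\rho-2b)\,q_{y'}(u)+2\delta d\,q_{x'}(u)\bigr),\\
q_y(u_1)&=\delta\theta\,\bigl((\rho+\bar\rho+2b)\,q_{x'}(u)-2d'q_{y'}(u)\bigr).
\end{align*}
If $b$ is a unit, take $\rho\in F_v$ with $\rho^2=b^2-D$ and $\rho\equiv-b$ modulo $v$. If $b$ is
not a unit, take $\rho\in\sqrt\delta\,F_v$, which is possible because $dd'-b^2/\delta$ is a
square. In both cases $\rho+\bar\rho+2b$ lies in the maximal ideal, so
\[\chi_v(q_y(u_1))=\chi_v(2d'\theta)\,\psi'_v(y').\]
By \eqref{eq:genus} for $K'$, this gives \eqref{eq:sign} as soon as $d'$ is a square or
$\ord_vq_y(u_1)$ is odd. The first holds when $b$ is not a unit. When $b$ is a unit, the displayed
formulas give $\ord_vq_y(u_1)=\ord_vq_x(u_1)+1$. The resultant of $q_x$ and $q_y$ is a unit
multiple of the unit $b^2-D$, so the smaller of these two valuations is even. Hence
$\ord_vq_y(u_1)$ is odd.
\end{proof}

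\subsection{An exchange formula}
Let $\Psi$ be a $\PGL_2(\C)$-invariant function of two oriented geodesics. For cycles
$Z=Z(d_1,1,\varphi)$ and $W=Z(d_2,\chi,\psi)$ on $Y_n$, put
\[\Psi(Z,W)=\sum\chi(g)\,\varphi(g^{-1}\cdot x)\,\psi(g^{-1}\cdot y)\,\Psi(\ell_x,\ell_y).\]
The sum is over the $G(F)$-orbits in
$\Omega_{d_1}(F)\times\Omega_{d_2}(F)\times G(\A_f)/U^\fp U_n$.

\begin{theorem}\label{thm:exchange}
Let $h_1$ be a polynomial in $\sigma$ and the $T_v$ with $v\in\Sigma$, and let $h\in\T_\C$. If
both sums converge absolutely, then
\[\Psi(h_1Z_{K,n},hW_{K',n})=\Psi(h_1Z_{K',n},hW_{K,n}).\]
\end{theorem}

\begin{proof}
The adjoint of $h_1$ lies in $\T_\C$, and $\varepsilon$ acts on $W_{K,n}$ and $W_{K',n}$ by the same
scalar. So we may assume that $h_1=1$ and that $h$ is a monomial as above. Group the terms by
$b=(x,y)$. On both sides $\Psi(\ell_x,\ell_y)$ is the same function of $b/\sqrt D$. Its
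coefficient on the left is $\prod_vI_v$ if a pair exists over $F$, and zero otherwise. The same
holds on the right with dual pairs.

Suppose that one of the two coefficients is non-zero. By Lemma \ref{lem:local}, pairs and dual
pairs then exist at all finite places. They exist at the infinite places by the bijection of
Case 1. Hence both exist over $F$, and they determine an element $\theta\in F^\times$. The two
coefficients agree by Lemma \ref{lem:local} and the product formula $\prod_v\chi_v(2\theta)=1$.
\end{proof}

\subsection{Linking numbers and the heat kernel}
Regard a $j$-chain on $Y_n$ as a current of degree $3-j$. We choose signs so that, for a $2$-chain
$C$, one has $\mathrm dC=\partial C$, and integrating $C$ over a transverse $1$-cycle $Z$ gives
the intersection number $Z\cdot C$. This number is defined whenever $Z$ does not meet
$\partial C$.

Let $\Delta$ be the Hodge Laplacian and $\Harm$ the space of square integrable harmonic $1$-forms
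on $Y_n$. For a $2$-chain $C$ and a $1$-cycle $W$, the harmonic projections
\[\bH(C)=\lim_{\tau\to\infty}\mathrm e^{-\tau\Delta}C,\qquad
\bH(W)=\lim_{\tau\to\infty}*\,\mathrm e^{-\tau\Delta}W\]
lie in $\Harm$. The limits exist in $L^2$, hence locally uniformly by elliptic regularity, and they
commute with Hecke operators. A harmonic function of finite energy on a complete manifold of finite
volume is locally constant, so $\Harm$ injects into $H^1(Y_n,\C)$. Dually, $\bH$ induces a
surjection
\begin{equation}\label{eq:onto}
H_1(Y_n,\C)\longrightarrow\Harm.
\end{equation}
For disjoint $1$-cycles $Z$ and $W$, with $W$ a boundary, put
\[\lk(Z,W)=\int_0^\infty\Bigl(\int_Z\mathrm d^*\mathrm e^{-\tau\Delta}W\Bigr)d\tau.\]

\begin{lemma}\label{lem:heat}
If the $1$-cycle $Z$ does not meet $\partial C$, then $\lk(Z,\partial C)$ converges and
\[Z\cdot C=\lk(Z,\partial C)+\int_Z\bH(C).\]
\end{lemma}

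\begin{proof}
Let $\phi(\tau)=\int_Z\mathrm e^{-\tau\Delta}C$. Exact forms integrate to zero over $Z$, so
$\phi'(\tau)=-\int_Z\mathrm d^*\mathrm e^{-\tau\Delta}\partial C$. Also
$\phi(\infty)=\int_Z\bH(C)$. The current $C$ is closed near $Z$. By de Rham's theorem and a
cut-off, it is the sum of three compactly supported currents: a smooth form whose integral over $Z$
is $Z\cdot C$, an exact current, and a current supported away from $Z$. The second contributes
nothing to $\phi$, and the contribution of the third tends to zero with $\tau$. Hence
$\phi(0^+)=Z\cdot C$.
\end{proof}

\begin{corollary}\label{cor:lk}
Let $h_1$ and $h$ be as in Theorem \ref{thm:exchange}. Each of the quantities
\[\lk(h_1Z_{K,n},hW_{K',n}),\qquad\lk(hW_{K',n},h_1Z_{K,n}),\qquad\int_{h_1Z_{K,n}}\bH(hW_{K',n})\]
is unchanged when $K$ and $K'$ are exchanged, provided that it is defined in both cases.
\end{corollary}

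\begin{proof}
The heat kernel of $Y_n$ is the sum of the translates of the heat kernel of $\HH^3$. By Gaussian
decay, this sum and its derivatives converge absolutely and locally uniformly. After unfolding,
each of
\[\int_Z\mathrm d^*\mathrm e^{-\tau\Delta}W,\qquad\int_W\mathrm d^*\mathrm e^{-\tau\Delta}Z,\qquad
\int_Z*\,\mathrm e^{-\tau\Delta}W\]
is therefore an absolutely convergent sum $\Psi(Z,W)$. Here $\Psi$ is the integral of an invariant
kernel over two complete geodesics. Apply Theorem \ref{thm:exchange} for each $\tau$, and then
integrate over $\tau$ or let $\tau\to\infty$.
\end{proof}

\section{$p$-adic families of cycles}

\subsection{Ordinary homology}
For each $n$, fix a polynomial $e\in\Z_p[\sU]$ which acts on $H_1(Y_n,\Z_p)$ as the projector onto
the ordinary part $M_n$, the largest summand on which $\sU$ is invertible. Let
\[\cR=\Z_p[\![X]\!][\varepsilon,\ T_v:v\in\Sigma]\]
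be the polynomial ring over $\Z_p[\![X]\!]$. It maps to $\T$ at every level. Extend
$r\mapsto r(\pi)$ to a homomorphism $\cR\to\Z_p$ by $X\mapsto0$.

\begin{proposition}\label{prop:Hida}
Assume $\LL_{K'}\neq0$. There are $s\in t\cR$ and $s'\in\cR$, with $s(\pi)\neq0$ and
$s(\pi)\LL_K=s'(\pi)\LL_{K'}$, such that for all $n$
\[s\,e\,H_1(Y_n,\Z_p)\subseteq e\,\T\,[W_{K',n}],\qquad e\bigl(s[W_{K,n}]-s'[W_{K',n}]\bigr)=0.\]
Moreover $e\,\omega_n=\omega_n$.
\end{proposition}

\begin{proof}
We first recall Hida's control argument \cite{Hid}. Let $n'\geq n$, let $Y'$ be the manifold of level
$U_n\cap U_0(\fp^{n'})$, and let $\Gamma$ be the group of the covering $Y_{n'}\to Y'$. There is a
$\sU$-equivariant exact sequence, with coefficients in $\Z_p$,
\[H_2(\Gamma,H_0(Y_{n'}))\to H_1(Y_{n'})_\Gamma\to H_1(Y')\to H_1(\Gamma,H_0(Y_{n'})).\]
By strong approximation, the connected components are detected by the reduced norm. So $\sU$ acts on
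$H_0$ as $N\fp$ times a permutation, and the outer terms have no ordinary part.

Next consider the trace from level $U_n\cap U_0(\fp^{j+1})$ to level $U_n\cap U_0(\fp^j)$, for
$j\geq n$. Its composite with translation by $\xi$, in either order, is $\sU$. So it is an
isomorphism on ordinary parts. We conclude that push-forward induces $(M_{n'})_\Gamma\simeq M_n$.

Hence the compact module $M=\varprojlim M_n$ surjects onto each $M_n$, and $M/XM=M_1$. It follows
that $M$ is finitely generated over $\Z_p[\![X]\!]$. The functional $\omega_1$ is $\sU$-invariant, so
$1$ is an eigenvalue of $\sU$ on every $M_n\otimes\Q_p$. The polynomial $e$ therefore takes the value
$1$ at $1$, and $e\,\omega_n=\omega_n$.

By Lemma \ref{lem:trace}, $w_K=(\sU^{-n}e[W_{K,n}])_n$ lies in $M$, and $\omega_1(w_K)=\LL_K$. Let
$\mathfrak q$ be the kernel of $\cR\to\Z_p$. By the choice of $\Sigma$, the $\Q_p$-vector space
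$M_{\mathfrak q}/\mathfrak qM_{\mathfrak q}$ is a line, on which $\omega_1$ is non-zero. By Nakayama's
lemma, $w_{K'}$ generates $M_{\mathfrak q}$. So $sM\subseteq\cR w_{K'}$ for some $s\notin\mathfrak q$,
which we may multiply by $t$. Choose $s'$ with $sw_K=s'w_{K'}$. The assertions follow by applying
$\omega_1$ and by projecting to $M_n$.
\end{proof}

\subsection{Darmon points as derivatives of intersection numbers}
Put
\[\sN=\sum_{j=0}^{p^m-1}\sigma^j,\qquad\sD=\sum_{j=0}^{p^m-1}j\sigma^j,\qquad\text{so that}\qquad
X\sD=p^m-\sN.\]
We now use a bar for push-forward from $Y_n$ to $Y_0(\fp^n)$. The cycle $\sN Z_{K,n}$ is the pull-back
of $Z_K$, so $\sN tZ_{K,n}$ is a boundary. Note also that $t(\pi)\lambda(J_K)\in\Z_p$.

\begin{proposition}\label{prop:derivative}
Let $W\in t\,\T\,W_{K',n}$, and let $C$ be a $2$-chain on $Y_n$ over $\Z_p$ with $\partial C=XW$.
Suppose that the cycle $\bar C$ is Poincar\'e dual to $\kappa\,\omega_n\in H^1(Y_0(\fp^n),\Z_p)$, with
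$\kappa\in\Z_p$. Then
\[\kappa\,t(\pi)\lambda(J_K)\equiv\lk(W,\sN tZ_{K,n})-(\sD tZ_{K,n})\cdot C\pmod{p^m},\]
and both terms on the right lie in $\Z_p$.
\end{proposition}

\begin{proof}
Choose $\mathbf A$ as in \S\ref{sec:Darmon}. By Lemma \ref{lem:disjoint} and general position, we may
assume that its edges avoid the image of $W$ in $Y$. Applying the $U_n$-invariant functional
$\varphi_n$ to the coefficients turns a chain on $Y$ with coefficients in $\Z[\cH]$ into a chain on
$Y_n$. This takes $\mathbf Z_K$ to $Z_{K,n}$. It takes $\mathbf A$ to a $2$-chain $A$ such that $\sN A$
is pulled back from $Y$.

Suppose that a simplex has coefficient $\sum_in_i[x_i]$ at some $g\in G(\A_f)$, and put
$\lambda_i=\lambda(q_{x_i}(e_1))$. By \eqref{eq:q}, the resulting multiplicities along the
$\sigma$-orbit of $g$ are given by the group ring element $\sum_in_i\sigma^{\lambda_i}$. If
$\sum_in_i=0$, this is $X$ times an element of augmentation $\sum_in_i\lambda_i$ modulo $p^m$. Hence
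\[tZ_{K,n}-\partial A=Xz\]
for a $1$-chain $z$, and $\bar z$ is a cycle modulo $p^m$. Under Shapiro's lemma, $\bar z$ is the image
of $t\mathbf Z_K-\partial\mathbf A$ under the map which sends $\sum_in_i[x_i]$ to the function
\[\PP^1(\cO/\fp^n)\longrightarrow\Z/p^m,\qquad u\longmapsto\sum_in_i\lambda(q_{x_i}(u)).\]
Comparing with Definition \ref{def:P}, we get $\omega_n(\bar z)\equiv t(\pi)\lambda(J_K)$.

Applying $\sD$ to the equation for $Xz$ gives $\sN z\equiv\partial\sD A-\sD tZ_{K,n}$ modulo $p^m$. We
intersect both sides with $C$. On the left,
\[\sN z\cdot C\equiv\bar z\cdot\bar C\equiv\kappa\,t(\pi)\lambda(J_K).\]
On the right, the symmetry of linking in dimension three gives
\[(\partial\sD A)\cdot C=(\partial C)\cdot\sD A=W\cdot(\sigma^{-1}-1)\sD A\equiv W\cdot\sN A.\]
By Lemma \ref{lem:heat}, $W\cdot\sN A=\lk(W,\sN tZ_{K,n})+\int_W\bH(\sN A)$. The closed form
$\bH(\sN A)$ is pulled back from $Y$. The push-forward of $W$ to $Y$ is in the image of $t$, so it is a
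boundary. Therefore the last integral vanishes.
\end{proof}

\section{The main result}

We can now compare the two Darmon points.

\begin{theorem}\label{thm:final}
If $L(E^{K'},1)\neq0$, then $\LL_{K'}\neq0$ and $\LL_{K'}\cdot J_K=\LL_K\cdot J_{K'}$ in
$\cO^\times\otimes\Q$.
\end{theorem}

\begin{proof}
The first assertion follows from Proposition \ref{prop:Wald}. The homomorphisms $\lambda$ separate the
elements of $\cO^\times\otimes\Q$, so it is enough to prove the identity after applying a fixed
$\lambda$. Take $s$ and $s'$ from Proposition \ref{prop:Hida}. Fix $n$, and abbreviate $Z_{K,n}$,
$Z_{K',n}$, $W_{K,n}$, $W_{K',n}$ to $Z$, $Z'$, $W$, $W'$.

\emph{Step 1: a surface bounded by genus cycles.} Choose a compact $2$-cycle on $Y_0(\fp^n)$ dual to
$\omega_n$, and lift it simplex by simplex to a chain $\mathscr S$ on $Y_n$. The push-forward of
$\partial\mathscr S$ is zero, so $\partial\mathscr S=X\gamma$ for a $1$-chain $\gamma$.

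We may assume that $\gamma$ is a cycle. Indeed, $\partial\gamma$ is $\sigma$-invariant, hence the
pull-back of a $0$-chain $\gamma_0$. Then $p^m\gamma_0=\partial\bar\gamma$, and $H_0$ is torsion-free, so
$\gamma_0=\partial\gamma_1$ for some $\gamma_1$. We subtract the pull-back of $\gamma_1$ from $\gamma$.

By Proposition \ref{prop:Hida}, there are $r\in e\T$ and $2$-chains $A_1$, $A_2$ over $\Z_p$ with
\[\partial A_1=se\gamma-rW',\qquad\partial A_2=e(sW-s'W').\]
Put $C=se\mathscr S-XA_1$. Then $\partial C=XrW'$, and $\bar C$ is dual to $s(\pi)\omega_n$. Define
\[C_1=s^2eC,\qquad C_2=ss'eC+XsrA_2,\qquad h=s^2er\in t\T.\]
A direct computation gives
\[\partial C_1=XhW',\qquad\partial C_2=XhW.\]
The cycles $\bar C_1$ and $\bar C_2$ are dual to $s(\pi)^3\omega_n$ and $s(\pi)^2s'(\pi)\omega_n$.

\emph{Step 2: harmonic parts.} By \eqref{eq:onto} and Proposition \ref{prop:Hida},
\begin{equation}\label{eq:gen}
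se\Harm\subseteq e\,\T_\C\,\bH(W').
\end{equation}
Since $r\in e\T$ and $XrW'$ is a boundary, \eqref{eq:gen} shows that $Xsr$ kills $\Harm$. It also gives
$r'\in e\T_\C$ with $se\bH(C)=r'\bH(W')$. Therefore
\[\bH(C_1)=\bH(sr'W'),\qquad\bH(C_2)=\bH(s'r'W')=\bH(sr'W).\]
The last equality holds because $r'\in e\T_\C$ and $e(sW-s'W')$ is a boundary.

\emph{Step 3: exchanging $K$ and $K'$.} By Lemma \ref{lem:heat} and Corollary \ref{cor:lk},
\begin{align*}
(\sD tZ)\cdot C_1&=\lk(\sD tZ,XhW')+\int_{\sD tZ}\bH(sr'W')\\
&=\lk(\sD tZ',XhW)+\int_{\sD tZ'}\bH(sr'W)=(\sD tZ')\cdot C_2.
\end{align*}
The same corollary gives $\lk(hW',\sN tZ)=\lk(hW,\sN tZ')$. Now apply Proposition
\ref{prop:derivative} to $(K,hW',C_1)$ and to $(K',hW,C_2)$. We find
\[t(\pi)s(\pi)^3\lambda(J_K)\equiv t(\pi)s(\pi)^2s'(\pi)\lambda(J_{K'})\pmod{p^{m(n)}}.\]
Neither side depends on $n$, and $m(n)\to\infty$. Hence $s(\pi)\lambda(J_K)=s'(\pi)\lambda(J_{K'})$.
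This is the required identity, because $s'(\pi)/s(\pi)=\LL_K/\LL_{K'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The set $\cK$ is defined by finitely many local conditions, and the twists $E^K$ have root number $+1$.
By \cite{FH} we may fix $K'\in\cK$ with $L(E^{K'},1)\neq0$. Put
\[P=P_{K'},\qquad c=\bigl(\sqrt{N\fd_{K'}}\,L(E^{K'},1)\bigr)^{-1}.\]
Given $K\in\cK$, choose $\chi$ for $K$ and $K'$, and let $b_K=\LL_K/\LL_{K'}\in\Q$. Then $P_K=b_KP$ by
Theorem \ref{thm:final}, and $b_K^2=c\sqrt{N\fd_K}\,L(E^K,1)$ by Proposition \ref{prop:Wald}.
\end{proof}

\end{document}
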